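\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sbn}{{\sf sbn}}
\newcommand{\tw}{{\sf tw}}
\newcommand{\Tr}{{\sf Trace}}
\newcommand{\obs}{{\sf Obs}}

\title{On the Size of Strict Brambles and of Treewidth Obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A \emph{strict bramble} is a family of connected vertex sets of a graph, any two of which intersect. A known min-max theorem says that a graph has either a lenient tree decomposition of width at most $k$ or a strict bramble of order greater than $k$. We strengthen this theorem by showing that the second alternative always has a small certificate: the bramble can be found in an induced minor on $2^{O(k\log k)}$ vertices, and it needs only $2^{O(k^2\log k)}$ sets. The same bounds follow for minors and ordinary brambles in the case of treewidth. In particular, every minor obstruction for treewidth at most $k$ has $2^{O(k\log k)}$ vertices, which improves the doubly exponential bound of Lagergren. We also prove that certificates of polynomial size do not exist: both parameters have obstructions on $2^{\Omega(\sqrt k)}$ vertices. Finally, we obtain an explicit algorithm that decides, in linear time for each fixed $k$, whether the strict bramble number is at most $k$. This answers a question of Lardas, Protopapas, Thilikos, and Zoros.
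\end{abstract}

\section{Introduction}

A graph that is not a forest contains a triangle as a minor, and the three sides of this triangle give three connected sets that intersect pairwise and have no common vertex. So the failure of acyclicity has a certificate whose size does not depend on the graph. In this paper we ask how large the corresponding certificates are for the strict bramble number, a parameter that extends acyclicity, and for treewidth.

\paragraph{Strict brambles.}
A \emph{strict bramble} of a graph $G$ is a family $\mathcal B$ of pairwise intersecting connected vertex sets. A \emph{cover} of $\mathcal B$ is a vertex set meeting all its members, and the \emph{order} of $\mathcal B$ is the least size of a cover. The largest order of a strict bramble of $G$ is the \emph{strict bramble number} $\sbn(G)$~\cite{KOY,ADMYY}. If the members are only required to intersect or be joined by an edge, we get the \emph{brambles} of Seymour and Thomas, whose largest order is $\tw(G)+1$~\cite{ST}.

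Lardas, Protopapas, Thilikos, and Zoros~\cite{LPTZ} proved that $\sbn(G)\le k$ is equivalent to each of three conditions: $G$ has a lenient tree decomposition of width at most $k$; $G$ is a minor of the lexicographic product of a tree and $K_k$; and $G$ is a spanning subgraph of a $k$-domino-tree. The first equivalence was obtained earlier by Bousquet, Li, and Vetta~\cite{BLV}, who speak of thickets and vine decompositions. These results do not bound, in terms of $k$, the size of the bramble that exists when the conditions fail.

\paragraph{Small certificates.}
Our main result (Theorem~\ref{thm:main}) adds two conditions to this list. Put
\[
f(k)=(7k+7)^{25(k+1)}.
\]
We prove that $\sbn(G)\le k$ holds as soon as it holds for all induced minors of $G$ on at most $f(k)$ vertices. We also prove that it is enough to exclude the strict brambles of order greater than $k$ that have at most $f(k)^k$ members.

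\paragraph{Obstructions.}
Let $\mathcal G_k$ be the class of graphs with $\sbn\le k$, and let $\obs(\mathcal G_k)$ be the set of minor-minimal graphs outside $\mathcal G_k$. This set is finite~\cite{RS}, and it is known for $k\le2$~\cite{LPTZ}. Our theorem bounds the size of its members by $f(k)$. This gives the explicit parameterized algorithm that is asked for in~\cite{LPTZ} (Corollary~\ref{cor:alg}).

\paragraph{Treewidth.}
Lagergren~\cite{Lag} bounded the size of the obstructions for treewidth at most $k$ by a function that is doubly exponential in $k^5$. To our knowledge, this has remained the best bound. We lower it to $2^{O(k\log k)}$, and we deduce that a graph of treewidth $k$ has a bramble of the optimal order $k+1$ with $2^{O(k^2\log k)}$ members (Theorem~\ref{thm:tw}). Smaller certificates were known at the price of a polylogarithmic loss in the width. Chekuri and Chuzhoy~\cite{CC} found such minors on $O(k^4)$ vertices, and Hatzel, Komosa, Pilipczuk, and Sorge~\cite{HKPS} found such brambles with $2^{\widetilde O(k)}$ members. Grohe and Marx~\cite{GM} showed that brambles of order linear in the treewidth may need exponentially many members.

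\paragraph{Lower bounds.}
In view of~\cite{CC}, one may hope that the obstructions have polynomial size. We disprove this by constructing obstructions on $2^{\Omega(\sqrt k)}$ vertices, both for treewidth and for the strict bramble number (Theorem~\ref{thm:lower}). We do not determine the exact exponent, which is left between $\sqrt k$ and $k\log k$.

\paragraph{Methods.}
We fix a minimum cover $W$ of a strict bramble in a minimal graph. In Section~\ref{sec:critical} we show that every other vertex lies in a small cut between two parts of $W$. In Section~\ref{sec:ladders} we show that certain well-connected chains of separators have polynomial length. In Section~\ref{sec:count} we combine these two facts to count the vertices.

Several ingredients come from earlier work. Decompositions with large leaf bags appear in the duality proofs of~\cite{ST,BLV}, and Korhonen and Lokshtanov~\cite{KL} decompose only the part of a graph that is relevant to a set $W$. Moving a separator into a bag along disjoint paths is the technique of~\cite{BD}. Shortening a chain of separators is the strategy of~\cite{Lag}, and doing all the work inside the chain at one favourable moment is in the spirit of the typical sequences of~\cite{BK}. The recursion along minimum separators is modelled on treewidth reduction~\cite{MOR} and flow augmentation~\cite{KKPW}. The gadget that transfers our results to treewidth is taken from~\cite{LPTZ}.

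\section{Preliminaries}

\paragraph{Graphs.}
Graphs are finite and, unless we say otherwise, simple. A vertex set is \emph{connected} if it is non-empty and induces a connected subgraph. We identify paths and components with their vertex sets. We write $N(C)$ for the set of vertices outside $C$ that have a neighbour in $C$, and $P[u,v]$ for the subpath of $P$ between $u$ and $v$. A set \emph{misses} another if they are disjoint.

\paragraph{Minors.}
A \emph{model} $\mu$ of $H$ in $G$ assigns pairwise disjoint connected \emph{branch sets} $\mu(x)\subseteq V(G)$ to the vertices of $H$, so that each edge $xy$ of $H$ is \emph{realized} by an edge of $G$ between $\mu(x)$ and $\mu(y)$. Such a model exists exactly when $H$ is a minor of $G$. An \emph{induced minor} is obtained by vertex deletions and edge contractions only.

\paragraph{Lenient tree decompositions.}
Let $T$ be a tree with a \emph{bag} $\chi(t)\subseteq V(G)$ at each node $t$. The \emph{trace} $\Tr(A)$ of a vertex or vertex set $A$ is the set of nodes whose bags meet $A$. The pair $(T,\chi)$ is a \emph{lenient tree decomposition} of $G$ if the trace of every vertex is connected, and the traces of adjacent vertices \emph{touch}, that is, intersect or are joined by an edge of $T$. Its \emph{width} is the largest size of a bag. If the traces of adjacent vertices always intersect, then $(T,\chi)$ is a \emph{tree decomposition}. Thus $\tw(G)<k$ means that $G$ has a tree decomposition whose bags have size at most $k$.

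The \emph{branches} at a node $t$ are the components of $T-t$. For an edge $tt'$ of $T$, the \emph{$t$-side} is the component of $T-tt'$ containing $t$. We use three standard facts.
\begin{itemize}
\item[(T1)] A connected set has a connected trace. So, if it meets two bags, it meets every bag between them. If it misses $\chi(t)$, its trace lies in one branch at $t$.
\item[(T2)] Pairwise intersecting subtrees of a tree share a node. So every strict bramble is covered by some bag.
\item[(T3)] A model $\mu$ of $H$ in $G$ \emph{induces} a lenient tree decomposition of $H$ on $T$, in which $x$ has the trace $\Tr(\mu(x))$. Its bag at $t$ has size at most $|\chi(t)\cap\bigcup_x\mu(x)|$. A tree decomposition induces a tree decomposition.
\end{itemize}

\begin{proposition}[\cite{BLV,LPTZ}]\label{prop:dual}
A graph $G$ has a lenient tree decomposition of width at most $k$ if and only if $\sbn(G)\le k$. Moreover, $\tw(G)\le 2\,\sbn(G)-1$.
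\end{proposition}

By (T3), it follows that $\sbn$ does not increase when we take minors.

\section{Critical graphs}\label{sec:critical}

Let $k\ge1$. A graph $G$ is \emph{$k$-critical} if $\sbn(G)>k$, while $\sbn(G-v)\le k$ and $\sbn(G/e)\le k$ for every vertex $v$ and every edge $e$.

Throughout Sections~\ref{sec:critical}--\ref{sec:count}, we fix a $k$-critical graph $G$, a strict bramble $\mathcal B$ of $G$ of order greater than $k$, and a minimum cover $W$ of $\mathcal B$. The members of $\mathcal B$ that avoid a given vertex $v$ form a strict bramble of $G-v$. Hence $|W|=k+1$, and $\sbn(G)=k+1$.

If $|X|\le k$, then some members of $\mathcal B$ miss $X$, and they all lie in one component $\beta(X)$ of $G-X$. Every set $\beta(X)$ meets $W$, and any two such sets intersect.

Call a lenient tree decomposition of $G$ \emph{relaxed} if each node whose bag has more than $k$ vertices is a leaf, its bag misses $W$, and the bag of its neighbour has at most $k$ vertices.

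\begin{lemma}\label{lem:relaxed}
$G$ has no relaxed decomposition.
\end{lemma}
\begin{proof}
Suppose it has one. By (T2), some bag $\chi(t)$ covers $\mathcal B$. Then $|\chi(t)|>k$, so $t$ is a leaf and $\chi(t)$ misses $W$. Every member of $\mathcal B$ meets $W$, so its trace contains both $t$ and another node. By (T1), the bag of the neighbour of $t$ covers $\mathcal B$. But this bag has at most $k$ vertices.
\end{proof}

\paragraph{Colourings.}
A \emph{colouring} of a vertex set gives each of its vertices one of the colours red, blue, and grey. For a colouring $\gamma$ of $V(G)$, let $Y(\gamma)$ consist of the grey vertices and of both ends of every red--blue edge. We say that $\gamma$ \emph{exposes} a vertex $v$ if $v$ is grey and there are both a red path and a blue path from a neighbour of $v$ to $W$. The two paths start at different neighbours, and they may be single vertices.

\begin{lemma}\label{lem:exposed}
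Every vertex $v\notin W$ is exposed by a colouring $\gamma$ with $|Y(\gamma)|\le2k+1$.
\end{lemma}
\begin{proof}
Let $(T,\chi)$ be a lenient tree decomposition of $G-v$ of width at most $k$. Suppose first that, for some node $t$, two components of $G-v-\chi(t)$ each meet $W$ and contain a neighbour of $v$. Then we colour one of them red, $\chi(t)\cup\{v\}$ grey, and everything else blue, and we are done.

Otherwise, for each node $t$, exactly one component $K_t$ of $G[\beta(\chi(t))]-v$ meets $W$. Let $t$ point to its neighbour in the branch that contains $\Tr(K_t)$. Since $T$ has fewer edges than nodes, some two adjacent nodes $t,t'$ point to each other. Colour a vertex of $G-v$ red if its trace lies in the $t$-side of $tt'$, and blue if it lies in the $t'$-side. Colour all other vertices, including $v$, grey. Then $Y(\gamma)\subseteq\chi(t)\cup\chi(t')\cup\{v\}$, the set $K_t$ is blue, and $K_{t'}$ is red.

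We claim that $v\in\beta(\chi(t'))$. If not, then $K_{t'}=\beta(\chi(t'))$, so $K_{t'}$ contains a vertex $u$ of $\beta(\chi(t))$. As $u$ is red, it lies in a component $D\ne K_t$ of $G[\beta(\chi(t))]-v$. In particular $v$ has a neighbour in $D$. The set $D$ misses $\chi(t)$ and contains the red vertex $u$, so its trace lies in the $t$-side. Thus $D\cup\{v\}$ is connected, contains $u$, and misses $\chi(t')$. This gives $v\in\beta(\chi(t'))$, a contradiction.

The claim implies that $v$ has a neighbour in $K_{t'}$. By symmetry it has one in $K_t$. Both sets are connected and meet $W$, so $v$ is exposed.
\end{proof}

\section{Ladders}\label{sec:ladders}

A \emph{ladder} of \emph{breadth} $\ell\ge1$ and \emph{length} $m$ in $G$ consists of pairwise disjoint vertex sets
\[
S_0,\ U_1,\ S_1,\ \dots,\ U_m,\ S_m,\ \text{ and }\ Z,
\]
where $|S_i|=\ell$ for all $i$ and $Z$ may be empty. Its \emph{blocks} are the sets $V_i=S_{i-1}\cup U_i\cup S_i$, and its \emph{interior} is $(V_1\cup\dots\cup V_m)\setminus(S_0\cup S_m)$. We require the following.
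\begin{itemize}
\item[(L1)] Every edge with an end in the interior has both ends in one block, or has its other end in $Z$.
\item[(L2)] There are $\ell$ disjoint paths $P_1,\dots,P_\ell$, the \emph{rails}. Each is a concatenation of $m$ paths, the $i$-th of which goes from $S_{i-1}$ to $S_i$ and has its internal vertices in $U_i$.
\item[(L3)] Each $U_i$ contains a connected set $R_i$, its \emph{rung}, that meets every rail and contains a neighbour of every vertex of $Z$.
\end{itemize}
Any run of consecutive blocks of a ladder forms a ladder with the same set $Z$.

\begin{lemma}\label{lem:ladder}
A ladder of breadth $\ell$ whose blocks miss $W$ has length at most $6(\ell+1)(k+1)$.
\end{lemma}
\begin{proof}
Suppose that a longer one exists. We shall construct a relaxed decomposition of $G$.

A \emph{sweep} of the block $V_i$ is a lenient tree decomposition of $G[V_i]$, of any width, together with a path in its tree, the \emph{spine}, whose first bag contains $S_{i-1}$ and whose last bag contains $S_i$. The \emph{load} of the sweep is the largest size of a bag on the spine. Let $h_i$ be the least load of a sweep of $V_i$. Then $\ell\le h_i\le2\ell$, since the spine can be one node with bag $S_{i-1}\cup S_i$, adjacent to a leaf with bag $U_i$.

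Put $r=3k+3$, so that the length exceeds $2(\ell+1)r$. Start at the index $c=(\ell+1)r+1$. As long as some index $j$ with $|j-c|\le r$ has $h_j>h_c$, replace $c$ by $j$. This happens at most $\ell$ times, so there always remain at least $r$ blocks on each side of $V_c$. Passing to the $2r+1$ blocks around the final $V_c$, we may assume that
\[
m=2r+1,\qquad c=r+1,\qquad h_i\le h_c\ \text{ for all } i .
\]

Let $x_a\in S_0$ and $y_a\in S_m$ be the ends of $P_a$, and let $G_0$ be $G$ minus the interior of the ladder. The first edge of $P_1$ joins $x_1$ to a vertex of $U_1$. Let $G'$ be obtained by contracting this edge into $x_1$. Then $G'$ contains $G_0$, the graphs $G[V_i\cup Z]$ for $i\ge2$, and the rails, with $P_1$ shortened. As $G$ is critical, $G'$ has a lenient tree decomposition $(T,\chi)$ of width at most $k$.

\medskip\noindent\emph{Step 1: no bag contains $Z$ and two vertices of every rail.}
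Suppose that $\chi(t)$ does. Take the model of $G_0$ in $G'$ in which $x_a$ is represented by the part of $P_a$ up to its first vertex in $\chi(t)$, the vertex $y_a$ by the part from its last vertex in $\chi(t)$ onwards, and every other vertex by itself. It induces a decomposition of $G_0$ of width at most $k$ whose bag at $t$ contains $S_0\cup S_m\cup Z$. Attach to $t$ a leaf whose bag is the interior of the ladder. By (L1) the result is a relaxed decomposition of $G$, contrary to Lemma~\ref{lem:relaxed}.

\medskip\noindent\emph{Step 2: choosing a node.}
We distinguish four groups of rungs:
\[
\underbrace{R_2,\dots,R_{k+2}}_{\text{far left}},\quad
\underbrace{R_{k+3},\dots,R_{c-1}}_{\text{near left}},\quad
\underbrace{R_{c+1},\dots,R_{c+2k+1}}_{\text{near right}},\quad
\underbrace{R_{c+2k+2},\dots,R_{c+3k+2}}_{\text{far right}}.
\]
Each far group has $k+1$ rungs and each near group has $2k+1$. Let $P_a^-$ be the part of $P_a$ from $S_{k+2}$ to $S_{c-1}$, and let $P_a^+$ be the part from $S_c$ to $S_{c+2k+1}$. Let $\mathcal L^-$ be the set of nodes whose bags contain $Z$ and meet every $P_a^-$. Define $\mathcal L^+$ in the same way from the paths $P_a^+$.

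Consider the sets that consist of $k+1$ near-left rungs together with either one path $P_a^-$ or one vertex of $Z$. They are connected by (L3), and any two share a rung. By (T2), some bag meets them all. This bag misses at least $k+1$ of the near-left rungs, so its node belongs to $\mathcal L^-$. Likewise $\mathcal L^+\neq\emptyset$. By Step~1, the sets $\mathcal L^-$ and $\mathcal L^+$ are disjoint. Let $\Pi$ be a shortest path in $T$ from $\mathcal L^-$ to $\mathcal L^+$, with ends $t^-$ and $t^+$. It has at least one edge, and all its bags contain $Z$.

Put $I=V_c\cup\bigcup_a(P_a^-\cup P_a^+)$. Choose a node $t$ of $\Pi$ that maximizes $|\chi(t)\cap I|$, and call this maximum $q$. Take the model of $G[V_c]$ in which the vertices of $S_{c-1}$ are represented by the paths $P_a^-$, those of $S_c$ by the paths $P_a^+$, and the others by themselves. It induces a sweep of $V_c$ with spine $\Pi$ and load at most $q$. Therefore
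\begin{equation}\label{eq:load}
h_i\le q\quad\text{for all } i .
\end{equation}

\noindent\emph{Step 3: there are a far-left rung $R$ and a far-right rung $R'$ that miss $\chi(t)$ and whose traces lie in different branches at $t$.}
Let $ss'$ be an edge of $\Pi$ incident with $t$, where $s$ is the end closer to $t^-$. Choose a near-left rung $J$ and a near-right rung $J'$ that miss $\chi(s)\cup\chi(s')$. Since $s'\notin\mathcal L^-$ and $Z\subseteq\chi(s')$, some $P_a^-$ misses $\chi(s')$. The connected set $P_a^-\cup J$ misses $\chi(s')$ and meets $\chi(t^-)$, so $\Tr(J)$ lies in the $s$-side of $ss'$. Symmetrically, $\Tr(J')$ lies in the $s'$-side. Hence these two traces lie in different branches at $t$.

By Step~1, some rail $P$ has at most one vertex in $\chi(t)$. Pick $u\in P\cap J$ and $u'\in P\cap J'$. By (T1), $P[u,u']$ meets $\chi(t)$. So the part of $P$ up to $u$ and the part from $u'$ onwards both miss $\chi(t)$. Let $R$ and $R'$ be any far-left and far-right rungs that miss $\chi(t)$. The first of these parts joins $R$ to $J$, and the second joins $J'$ to $R'$. By (T1), the rungs $R$ and $R'$ are as required.

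\medskip\noindent\emph{Step 4: inserting the ladder at $t$.}
Let $T^+$ be the branch at $t$ that contains $\Tr(R')$, and let $T^-$ be the union of the other branches. Pick $u_a\in P_a\cap R$ and $u_a'\in P_a\cap R'$. Cutting each rail into two paths, which represent $x_a$ and $y_a$, gives a model of $G_0$ in $G'$ in which all other vertices represent themselves. Let $(T,\chi^-)$ be the decomposition of $G_0$ induced when each $P_a$ is cut just before $u'_a$. Let $(T,\chi^+)$ be the one induced when each $P_a$ is cut just after $u_a$. Both have width at most $k$.

Every $P_a$ meets $\chi(t)$ strictly between $u_a$ and $u_a'$. Hence $S_0\subseteq\chi^-(t)$ and $S_m\subseteq\chi^+(t)$. The set $F=\chi^-(t)\cap\chi^+(t)$ therefore consists of
\begin{itemize}
\item the vertices of $\chi(t)$ in $V(G_0)\setminus(S_0\cup S_m)$, which include $Z$;
\item the vertices $x_a$ for which $P_a[x_a,u_a]$ meets $\chi(t)$;
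\item the vertices $y_a$ for which $P_a[u'_a,y_a]$ meets $\chi(t)$.
\end{itemize}
These vertices are accounted for by distinct vertices of $\chi(t)\setminus I$. Thus $|F|\le k-q$.

By \eqref{eq:load}, every block has a sweep of load at most $q$. Join the last spine node of each of these sweeps to the first spine node of the next, and let $\Sigma$ be the concatenated spine. Merge every subtree hanging from $\Sigma$ into one leaf, whose bag is the union of the merged bags. Add $F$ to every bag of $\Sigma$. Finally, attach the branches in $T^-$, with the bags $\chi^-$, to the first node of $\Sigma$, and attach $T^+$, with the bags $\chi^+$, to the last node of $\Sigma$. Each branch is attached by its former neighbour of $t$.

We check that this is a lenient tree decomposition of $G$. The traces of the interior vertices are connected by construction. A vertex of $G_0$ outside $S_0\cup S_m$ keeps its trace, with $t$ replaced by $\Sigma$. Consider now $x_a$. It lies in $\chi^-(t)$ and in the first bag of $\Sigma$, so the part of its new trace outside $T^+$ is connected. Its trace under $\chi^+$ contains $\Tr(u_a)\subseteq T^-$. So if this trace meets $T^+$, then it contains $t$. In that case $x_a\in F$, and $x_a$ lies in all bags of $\Sigma$. Hence the new trace of $x_a$ is connected, and the argument for $y_a$ is symmetric.

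The new trace of each vertex of $G_0$ contains its trace under $\chi$, with $t$ replaced by $\Sigma$. So the ends of each edge of $G_0$ have touching traces. The sweeps take care of the edges inside blocks. By (L1), every remaining edge joins the interior to $Z$. Its ends have touching traces because $Z$ lies in all bags of $\Sigma$, while every interior vertex lies in a bag of $\Sigma$ or of a leaf adjacent to $\Sigma$.

The bags of $\Sigma$ have size at most $q+|F|\le k$, and those of $T^-$ and $T^+$ have size at most $k$. The remaining bags belong to leaves adjacent to $\Sigma$, and they miss $W$. So the decomposition is relaxed, contrary to Lemma~\ref{lem:relaxed}.
\end{proof}

\section{Counting exposed vertices}\label{sec:count}

A \emph{piece} is a pair $(C,\sigma)$, where $C\subseteq V(G)\setminus W$ is connected and $\sigma$ is a colouring of $N(C)$. Let $C_{\rm red}$ and $C_{\rm blue}$ be the sets of vertices of $C$ that have a red, respectively blue, neighbour in $N(C)$. A \emph{crossing path} is a path in $G[C]$ from $C_{\rm red}$ to $C_{\rm blue}$, possibly a single vertex. Let $\lambda=\lambda(C,\sigma)$ be the largest number of disjoint crossing paths, and let $\zeta=\zeta(C,\sigma)$ be the number of grey vertices of $N(C)$.

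A \emph{separation} of $G[C]$ is a pair $(A,B)$ with $A\cup B=C$ and no edge between $A\setminus B$ and $B\setminus A$. It is \emph{tight} if $C_{\rm red}\subseteq A$, $C_{\rm blue}\subseteq B$, and $|A\cap B|=\lambda$. By Menger's theorem tight separations exist, and their sets $A\cap B$ are exactly the sets of $\lambda$ vertices of $C$ that meet all crossing paths. We call these sets \emph{tight separators}. Write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. By submodularity, if two separations are tight, then so are $(A\cup A',B\cap B')$ and $(A\cap A',B\cup B')$.

A subset of $C$ is \emph{full} if it is connected, contains a tight separator, and contains a neighbour of every grey vertex of $N(C)$.

\begin{lemma}\label{lem:split}
Let $(C,\sigma)$ be a piece with $\lambda\ge1$. There is a sequence
\[
(\emptyset,C)=(A_0,B_0)\le(A_1,B_1)\le\dots\le(A_n,B_n)=(C,\emptyset),\qquad n\le12(\lambda+1)(k+1)+5,
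\]
in which all terms but the first and the last are tight, such that none of the sets $C\setminus(A_{i-1}\cup B_i)$ contains a full set.
\end{lemma}
\begin{proof}
Take a maximal chain $(A_1,B_1)<\dots<(A_{N-1},B_{N-1})$ of tight separations, and add $(A_0,B_0)=(\emptyset,C)$ and $(A_N,B_N)=(C,\emptyset)$. Put $S_i=A_i\cap B_i$ and $U(i,j)=C\setminus(A_i\cup B_j)$.

No set $U(i,i+1)$ contains a tight separator. Indeed, suppose that $(A,B)$ is tight and that $A\cap B\subseteq U(i,i+1)$. Then
\[
\big((A\cup A_i)\cap A_{i+1},\ (B\cap B_i)\cup B_{i+1}\big)
\]
is a tight separation between the terms $i$ and $i+1$. Its separator contains $A\cap B$, so it differs from both terms. This contradicts maximality.

Set $i_0=0$. Given $i_{j-1}$, let $i_j$ be the least larger index such that $U(i_{j-1},i_j)$ contains a full set, and stop at $i_m$ when there is no such index. Suppose that $m\ge3$. We claim that the sets
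\[
S_{i_1},\ U(i_1,i_2),\ S_{i_2},\ \dots,\ S_{i_{m-1}},
\]
together with the set $Z$ of grey vertices of $N(C)$, form a ladder of breadth $\lambda$ and length $m-2$.

Fix $\lambda$ disjoint crossing paths. Each meets every tight separator exactly once, and its vertices in $U(i,j)$ are those strictly between its vertices in $S_i$ and $S_j$. A full set meets all these paths. So the separators listed are pairwise disjoint, and (L2) and (L3) hold with the full sets as rungs. The interior lies in $U(i_1,i_{m-1})$, which misses $C_{\rm red}\cup C_{\rm blue}$. Hence its neighbours outside $C$ are grey. Since the separations are nested, (L1) follows. This proves the claim.

Lemma~\ref{lem:ladder} now gives $m\le6(\lambda+1)(k+1)+2$. Keep only the terms with the indices $0$, $N$, and $i_j-1,i_j$ for $1\le j\le m$. There are at most $2m+1$ pairs of consecutive kept indices. Each has the form $(i,i+1)$, $(i_{j-1},i_j-1)$, or $(i_m,N)$, and in each case the corresponding set $U$ contains no full set.
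\end{proof}

For a piece $(C,\sigma)$ and an integer $\kappa$, let $E(C,\sigma,\kappa)$ be the set of vertices of $C$ that are exposed by some colouring $\gamma$ of $V(G)$ that extends $\sigma$ and satisfies $|Y(\gamma)\cap C|\le\kappa$. Define
\[
\Phi(C,\sigma,\kappa)=3\kappa-\lambda+\zeta,\qquad K=k+1,\qquad Q=(7K)^4 .
\]

Suppose that $E(C,\sigma,\kappa)\ne\emptyset$, as witnessed by $\gamma$. The red and the blue path to $W$ show that $N(C)$ contains both colours, so $\lambda\ge1$. Every crossing path contains a grey vertex or an end of a red--blue edge, so $\lambda\le\kappa$. In particular $\Phi\ge2$.

\begin{lemma}\label{lem:count}
If $\kappa\le2k+1$ and $E(C,\sigma,\kappa)\neq\emptyset$, then $|E(C,\sigma,\kappa)|\le Q^{\Phi(C,\sigma,\kappa)}$.
\end{lemma}
\begin{proof}
We use induction on $\Phi=\Phi(C,\sigma,\kappa)$. Take the sequence of Lemma~\ref{lem:split}, and put $S_i=A_i\cap B_i$ and $U_i=C\setminus(A_{i-1}\cup B_i)$. Fix $\lambda$ disjoint crossing paths $P_1,\dots,P_\lambda$.

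At most $n\lambda$ vertices lie in the sets $S_i$. Let $v$ be any other vertex of $E(C,\sigma,\kappa)$, and let $\gamma$ witness this. Then $v$ lies in a component $D$ of some $G[U_i]$, and $N(D)\subseteq S_{i-1}\cup S_i\cup N(C)$. Let $\sigma'$ be the restriction of $\gamma$ to $N(D)$, and put
\[
d=|Y(\gamma)\cap(C\setminus D)|,\qquad\lambda'=\lambda(D,\sigma'),\qquad\zeta'=\zeta(D,\sigma').
\]
Then $v\in E(D,\sigma',\kappa-d)$. Call a crossing path of $(C,\sigma)$ \emph{regular} if it misses $Y(\gamma)\setminus D$. At most $d$ of the paths $P_a$ are irregular.

\medskip\noindent\emph{The potential drops.}
Extend a regular path by a red vertex of $N(C)$ at its start and a blue one at its end. On the extended path, no vertex outside $D$ is grey, and any two consecutive vertices outside $D$ have the same colour. So the path enters $D$ from a red vertex and next leaves it to a blue vertex at least once. In other words, every regular path contains a crossing path of $(D,\sigma')$. Hence $\lambda'\ge\lambda-d$. Also $\zeta'\le\zeta+d$, because the grey vertices of $N(D)\cap C$ belong to $Y(\gamma)$. The potential thus drops by at least $3d-d-d=d$.

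Suppose that $d=0$. Then every crossing path of $(C,\sigma)$ is regular, so a tight separator of $(D,\sigma')$ meets all of them. Moreover, all grey vertices of $N(D)$ lie in $N(C)$. If both $\lambda'=\lambda$ and $\zeta'=\zeta$, then $D$ is full, which is impossible. So $\lambda'>\lambda$ or $\zeta'<\zeta$. In all cases,
\begin{equation}\label{eq:drop}
\Phi(D,\sigma',\kappa-d)\le\Phi-\max\{d,1\}.
\end{equation}

\noindent\emph{There are few pieces.}
We bound the number of pieces $(D,\sigma')$ that arise with a given $d$. There are $n$ choices of $i$. If $P_a$ is regular, then its part up to $S_{i-1}$ avoids $D$ and is therefore red. Likewise its part from $S_i$ onwards is blue. (Here $S_0=S_n=\emptyset$, and we ignore the corresponding part.) So the colouring of $S_{i-1}\cup S_i$ is determined once we list at most $d$ irregular paths, each with two colours. This leaves at most $(9\lambda+1)^d$ possibilities.

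Fix $i$ and one colouring of $S_{i-1}\cup S_i$ that arises in this way, say from $\gamma$. Together with $\sigma$, it determines the colouring of $N(U_i)$. The set $D$ must be a component of $G[U_i]$ with both a red and a blue neighbour. Every such component meets $Y(\gamma)$, so there are at most $\kappa$ of them. Hence at most $n\kappa(9\lambda+1)^d$ pieces arise with the value $d$.

\medskip
We have $\lambda\le\kappa<2K$, $n\le24K^2+5\le26K^2$, and $9\lambda+1\le18K\le Q/2$. By \eqref{eq:drop} and induction,
\[
|E(C,\sigma,\kappa)|\le n\kappa\Big(1+Q^{\Phi-1}+\sum_{d\ge1}(18K)^dQ^{\Phi-d}\Big)
\le52K^3(2+36K)\,Q^{\Phi-1}\le Q^{\Phi}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:size}
Every $k$-critical graph has at most $f(k)$ vertices.
\end{lemma}
\begin{proof}
Let $v\notin W$, and let $\gamma$ be given by Lemma~\ref{lem:exposed}. Let $C$ be the component of $G-W$ containing $v$, and let $\sigma$ be the restriction of $\gamma$ to $N(C)$. The grey vertices of $N(C)$ belong to $Y(\gamma)$, so $v\in E(C,\sigma,2k+1-\zeta)$. The potential of this triple is at most $6k+2$.

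There are $3^K$ colourings of $W$. For each one that arises, at most $2k+1$ components of $G-W$ have both a red and a blue neighbour, since each such component meets $Y(\gamma)$. By Lemma~\ref{lem:count},
\[
|V(G)|\le K+3^K\cdot2K\cdot(7K)^{24K-16}\le(7K)^{25K}=f(k).\qedhere
\]
\end{proof}

\section{The min-max theorem with small certificates}

We can now prove the main result. By~\cite{LPTZ}, the statements below are also equivalent to the two characterizations by lexicographic products and by $k$-domino-trees.

\begin{theorem}\label{thm:main}
For every graph $G$ and every $k\ge1$, the following are equivalent, where $f(k)=(7k+7)^{25(k+1)}$.
\begin{enumerate}
\item $G$ admits a lenient tree decomposition whose bags have size at most $k$.
\item Every strict bramble of $G$ has order at most $k$.
\item Every strict bramble of $G$ with at most $f(k)^k$ members has order at most $k$.
\item Every induced minor $H$ of $G$ with at most $f(k)$ vertices satisfies $\sbn(H)\le k$.
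\end{enumerate}
In particular, every graph in $\obs(\mathcal G_k)$ has at most $f(k)$ vertices.
\end{theorem}
\begin{proof}
$(1\Leftrightarrow2)$ is Proposition~\ref{prop:dual}, $(2\Rightarrow3)$ is trivial, and $(2\Rightarrow4)$ holds because $\sbn$ is minor-monotone.

$(4\Rightarrow2)$. If $\sbn(G)>k$, take an induced minor $H$ of $G$ with $\sbn(H)>k$ and with as few vertices as possible. It is $k$-critical, so $|V(H)|\le f(k)$ by Lemma~\ref{lem:size}.

$(3\Rightarrow4)$. Let $H$ be a minor of $G$ with model $\mu$ and at most $f(k)$ vertices, and suppose that $H$ has a strict bramble of order greater than $k$. For each set of $k$ vertices of $H$, keep one member that misses it. The kept members form a strict bramble of order greater than $k$, and there are at most $f(k)^k$ of them. Replace each of them, $B$, by $\bigcup_{x\in B}\mu(x)$. This gives a strict bramble of $G$. A cover $X$ of it yields the cover $\{x\mid\mu(x)\cap X\ne\emptyset\}$ in $H$, which is no larger than $X$. So its order is greater than $k$.

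The last assertion holds because the graphs in $\obs(\mathcal G_k)$ are $k$-critical.
\end{proof}

\paragraph{An algorithm.}
We use two known algorithms on $n$-vertex graphs $G$. In time $2^{w^{O(1)}}n$, one can either find a tree decomposition witnessing $\tw(G)\le w$ or report that $\tw(G)>w$~\cite{Bod}. Given such a decomposition, one can test whether an $h$-vertex graph is a minor of $G$ in time $2^{(w+h)^{O(1)}}n$~\cite{ADFST}.

\begin{corollary}\label{cor:alg}
There is an explicit algorithm that, given an $n$-vertex graph $G$ and $k\ge1$, decides whether $\sbn(G)\le k$ in time $2^{2^{O(k\log k)}}\cdot n$.
\end{corollary}
\begin{proof}
In a lenient tree decomposition, we may contract any edge of the tree one of whose bags contains the other. So an $h$-vertex graph has an optimal decomposition with at most $h$ nodes, and exhaustive search computes its strict bramble number in time $2^{h^{O(1)}}$. List in this way all graphs $H$ with at most $f(k)$ vertices and $\sbn(H)>k$. If $\tw(G)>2k-1$, reject, as Proposition~\ref{prop:dual} allows. Otherwise, accept if and only if no listed graph is a minor of $G$. This is correct by Theorem~\ref{thm:main}.
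\end{proof}

\section{Minor obstructions for treewidth}

Fix $k\ge1$. For a loopless multigraph $G$, let $G^*$ be obtained by replacing each edge $uv$ with $2k$ new vertices, each adjacent to $u$ and $v$. The next lemma is the reduction of~\cite{LPTZ}, with one more new vertex per edge.

\begin{lemma}\label{lem:star}
$\tw(G)<k$ if and only if $\sbn(G^*)\le k$.
\end{lemma}
\begin{proof}
Take a tree decomposition of $G$ with bags of size at most $k$. For each new vertex $s$, attach a leaf with bag $\{s\}$ to a node whose bag contains both neighbours of $s$. This gives a lenient tree decomposition of $G^*$ of width at most $k$.

Conversely, let $(T,\chi)$ be such a decomposition of $G^*$. Suppose that the ends of an edge $uv$ of $G$ have disjoint traces. Let $tt'$ be the first edge of the path from $\Tr(u)$ to $\Tr(v)$. The traces of the $2k$ new vertices of $uv$ touch both $\Tr(u)$ and $\Tr(v)$, so each contains $t$ or $t'$. Since also $u\in\chi(t)$, we get $|\chi(t)\cup\chi(t')|>2k$, a contradiction. So restricting the bags to $V(G)$ gives a tree decomposition of $G$.
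\end{proof}

\begin{lemma}\label{lem:transfer}
Let $G$ be a minor-minimal graph of treewidth at least $k$, and let $H\in\obs(\mathcal G_k)$ be a minor of $G^*$. Then $|E(G)|\le(2k+2)|V(H)|$.
\end{lemma}
\begin{proof}
Fix a model of $H$ in $G^*$ and one realizing edge for each edge of $H$. Mark an edge of $G$ if one of its new vertices is an entire branch set or is incident with a chosen realizing edge. At most $|V(H)|+|E(H)|$ edges are marked.

Suppose that $e=uv$ is unmarked. If $u$ and $v$ lie in one branch set, then no other branch set contains a new vertex of $e$. So $H$ is a minor of $(G/e)^*$, where $G/e$ keeps its parallel edges. Otherwise, each new vertex of $e$ that is used by the model has exactly one neighbour in its branch set and can be removed from it. So $H$ is a minor of $(G-e)^*$. In both cases, Lemma~\ref{lem:star} and the minimality of $G$ give $\sbn(H)\le k$, a contradiction.

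Hence $|E(G)|\le|V(H)|+|E(H)|$. As $H$ is $k$-critical, $\sbn(H)=k+1$. So $\tw(H)\le2k+1$, and therefore $|E(H)|\le(2k+1)|V(H)|$.
\end{proof}

\begin{theorem}\label{thm:tw}
Let $k\ge1$. Every minor-minimal graph of treewidth at least $k$ has at most $(2k+2)f(k)=2^{O(k\log k)}$ edges. Every graph of treewidth at least $k$ has a bramble of order at least $k+1$ with $2^{O(k^2\log k)}$ members.
\end{theorem}
\begin{proof}
Let $G$ be minor-minimal. By Lemma~\ref{lem:star}, $G^*$ has a minor in $\obs(\mathcal G_k)$. The first claim now follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:transfer}.

Such a graph $G$ has no isolated vertices, so it has $2^{O(k\log k)}$ vertices. By~\cite{ST}, it has a bramble of order at least $k+1$. Keep one member for each set of $k$ vertices, and lift the result along a model, as in the proof of Theorem~\ref{thm:main}. This gives the second claim.
\end{proof}

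\section{Large obstructions}

The number of members in statement~3 of Theorem~\ref{thm:main} has to be at least exponential. Indeed, the $(k+1)$-subsets of $V(K_{2k+1})$ form a strict bramble of order $k+1$. In any strict bramble of this graph of order greater than $k$, each member is a cover and so has at least $k+1$ vertices. Each $k$-set is missed by a member, which must be its complement. So all $\binom{2k+1}{k}$ of these sets are needed.

We now turn to statement~4. The construction below doubles the number of indispensable edges at each step. It places two copies of the previous graph in series, next to a large clique. A good decomposition has to deal with this clique before or after both copies, and each choice makes one of the copies more expensive.

\begin{lemma}\label{lem:gadget}
Let $d\ge0$, $b=(d+1)^2+3$, and $p=(d+2)^2+2$. There is a graph $D$ with two disjoint cliques $X,X'$ of size $b$, with $b$ disjoint paths from $X$ to $X'$, and with $2^d$ \emph{special} edges, none inside $X$ or inside $X'$, such that the following hold.
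\begin{enumerate}
\item[(a)] If $(T,\chi)$ is a tree decomposition of $D$ with $X\subseteq\chi(s)$ and $X'\subseteq\chi(s')$, then some bag on the path from $s$ to $s'$ has size at least $p$.
\item[(b)] For each special edge $e$, the graph $D-e$ has a path decomposition with bags of size at most $p-1$, whose first bag contains $X$ and whose last bag contains $X'$, and in which the two ends of $e$ lie in consecutive bags.
\end{enumerate}
\end{lemma}
\begin{proof}
For $d=0$, take cliques $X=\{x_1,\dots,x_4\}$ and $X'=\{x'_1,\dots,x'_4\}$, and add the edges $x_ix_i'$ for all $i$, the edge $x_2x_1'$, and the special edge $x_1x_2'$. The traces of the clique $\{x_1,x_2,x_1',x_2'\}$ all meet the path from $s$ to $s'$. By (T2), some bag on that path contains this clique. The bag also meets the edges $x_3x_3'$ and $x_4x_4'$, which proves (a). For (b), use the bags $\{x_i,\dots,x_4,x_1',\dots,x_i'\}$ for $i=1,\dots,4$.

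Now let $D$ be given for $d$, and put $q=2d+3$. The parameters for $d+1$ are $b^+=b+q$ and
\begin{equation}\label{eq:par}
p^+=p+q+2=b+2q+1\le2b+q .
\end{equation}
Take two copies $D_1,D_2$ of $D$, and identify the clique $X'$ of $D_1$ with the clique $X$ of $D_2$. Call the resulting clique $M$. Let $X_1$ be the clique $X$ of $D_1$, and let $X_2$ be the clique $X'$ of $D_2$. The graph $D^+$ is obtained by adding
\begin{itemize}
\item a vertex $y$ adjacent to all of $X_1\cup X_2$;
\item a clique $Z_1\cup Z_2$ on $2q$ new vertices, with $|Z_i|=q$ and with all edges between $Z_i$ and $X_i$;
\item all edges between $M$ and two chosen vertices $z_1\in Z_1$ and $z_2\in Z_2$.
\end{itemize}
Its two distinguished cliques are $X_1\cup Z_1$ and $X_2\cup Z_2$. They are joined by $b$ disjoint paths through $D_1\cup D_2$ and by a matching of size $q$ between $Z_1$ and $Z_2$. Its special edges are those of $D_1$ and $D_2$.

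\medskip\noindent\emph{Proof of (b).}
Let $e$ be special in $D_1$. Start with the bag $X_1\cup Z_1\cup Z_2$. Continue with the decomposition of $D_1-e$ given by (b), adding $Z_2\cup\{y,z_1\}$ to each bag. Finish with a path decomposition of $D_2$ from $M$ to $X_2$ with bags of size at most $p$, adding $Z_2\cup\{y\}$ to each bag. Such a decomposition of $D_2$ arises from (b) by adding one end of the deleted edge to the neighbouring bag that contains the other end. By \eqref{eq:par}, all bags have size at most $p^+-1$.

If $e$ is special in $D_2$, use the mirror image: add $Z_1\cup\{y\}$ along $D_1$, add $Z_1\cup\{y,z_2\}$ along $D_2-e$, and end with the bag $X_2\cup Z_1\cup Z_2$.

\medskip\noindent\emph{Proof of (a).}
Let $\Pi$ be the path from $s$ to $s'$, ordered in this direction. By (T2), some node $w$ of $\Pi$ has $Z_1\cup Z_2\subseteq\chi(w)$. The bags of $\Pi$ up to $w$ contain $Z_1$, and those from $w$ onwards contain $Z_2$.

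Choose nodes whose bags contain the cliques $X_1\cup\{y\}$, $M\cup\{z_1,z_2\}$, and $X_2\cup\{y\}$. Let $s_1$, $u$, and $s_2$ be the respective nearest nodes of $\Pi$. By (T1), the bags of $\Pi$ up to $s_1$ contain $X_1$, and those from $s_2$ onwards contain $X_2$. Similarly, the bags up to $u$ contain $z_1$, and those from $u$ onwards contain $z_2$. Moreover, $\chi(u)$ meets each of the $b$ paths of $D_1$ and each of the $b$ paths of $D_2$.

If $u\le s_1$, then $\chi(u)$ contains $X_1$, at least $b$ vertices of $D_2$, and at least $q$ vertices of $Z_1\cup Z_2$. So its size is at least $2b+q\ge p^+$. The case $u\ge s_2$ is symmetric. We may thus assume that $s_1<u<s_2$. Then $y$ lies in all bags from $s_1$ to $s_2$.

If $s_1\le w\le s_2$, then $\chi(w)$ contains $Z_1\cup Z_2\cup\{y\}$ and meets the $b$ paths through $D_1\cup D_2$. So its size is at least $b+2q+1=p^+$.

If $w<s_1$, take the model of $D_1$ in which each vertex of $M$ is represented by its path in $D_2$, and every other vertex by itself. In the induced tree decomposition of $D_1$, the bag at $s_1$ contains $X_1$ and the bag at $u$ contains $M$. By induction and (T3), some original bag between $s_1$ and $u$ has at least $p$ vertices in $D_1\cup D_2$. It also contains $Z_2$, $y$, and $z_1$. So its size is at least $p+q+2=p^+$. If $w>s_2$, the same argument applies to $D_2$, between $u$ and $s_2$, with $Z_1$, $y$, and $z_2$.
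\end{proof}

\begin{theorem}\label{thm:lower}
For every $k\ge5$, some minor-minimal graph of treewidth at least $k$ has at least $2^{\sqrt{k-1}-3}$ edges, and some graph in $\obs(\mathcal G_k)$ has at least $2^{\sqrt{k-1}-3}/(2k+2)$ vertices.
\end{theorem}
\begin{proof}
Let $d=\lfloor\sqrt{k-1}\rfloor-2$, and take $D$ from Lemma~\ref{lem:gadget}. Every clique lies in a bag, so (a) gives $\tw(D)\ge(d+2)^2+1$. For a special edge $e$, property (b) gives $\tw(D-e)\le(d+2)^2$. Identifying the ends of $e$ in the same decomposition gives $\tw(D/e)\le(d+2)^2$.

Add $k-1-(d+2)^2$ universal vertices to $D$, one at a time. Each raises the treewidth by exactly one. The resulting graph $\widehat D$ has treewidth at least $k$, while deleting or contracting any special edge leaves treewidth less than $k$.

Let $G$ be a minor of $\widehat D$ that is minor-minimal with $\tw(G)\ge k$. Fix a model of $G$ and one realizing edge for each edge of $G$. Suppose that a special edge $e$ is not among the chosen edges. Then $G$ is a minor of $\widehat D/e$ if the ends of $e$ lie in one branch set, and of $\widehat D-e$ otherwise. Both are impossible, so $|E(G)|\ge2^d\ge2^{\sqrt{k-1}-3}$.

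By Lemma~\ref{lem:star}, $G^*$ has a minor $H\in\obs(\mathcal G_k)$. Lemma~\ref{lem:transfer} gives $|V(H)|\ge|E(G)|/(2k+2)$.
\end{proof}

A graph of treewidth $O(k)$ has $O(k)$ edges per vertex. So the treewidth obstructions of Theorem~\ref{thm:lower} also have $2^{\Omega(\sqrt k)}$ vertices.

\section{Open problems}

For both parameters, the largest obstruction has between $2^{\Omega(\sqrt k)}$ and $2^{O(k\log k)}$ vertices, and we have not closed this gap. In our construction, the $d$-th doubling costs $\Theta(d)$ units of width. We do not know whether such a cost is unavoidable, in which case the right exponent would be close to $\sqrt k$. A first step would be to prove an upper bound of $2^{O(k)}$.

The number of members needed for a strict bramble of order $k+1$ is, in the worst case, between $\binom{2k+1}{k}$ and $2^{O(k^2\log k)}$. Is it $2^{O(k)}$?

Finally, Theorem~\ref{thm:lower} concerns minors that keep the treewidth exactly. It leaves open the question of Chekuri and Chuzhoy~\cite{CC} whether a minor of polynomial size can keep the treewidth up to a constant factor.

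\begin{thebibliography}{99}

\bibitem{ADFST} I.~Adler, F.~Dorn, F.~V. Fomin, I.~Sau, and D.~M. Thilikos. Faster parameterized algorithms for minor containment. \emph{Theoret. Comput. Sci.}, 412(50):7018--7028, 2011.

\bibitem{ADMYY} I.~Aidun, F.~Dean, R.~Morrison, T.~Yu, and J.~Yuan. Treewidth and gonality of glued grid graphs. arXiv:1808.09475.

\bibitem{BD} P.~Bellenbaum and R.~Diestel. Two short proofs concerning tree-decompositions. \emph{Combin. Probab. Comput.}, 11(6):541--547, 2002.

\bibitem{Bod} H.~L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.}, 25(6):1305--1317, 1996.

\bibitem{BK} H.~L. Bodlaender and T.~Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. \emph{J. Algorithms}, 21(2):358--402, 1996.

\bibitem{BLV} N.~Bousquet, Z.~Li, and A.~Vetta. Coalition games on interaction graphs: a horticultural perspective. arXiv:1502.07713, 2015.

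\bibitem{CC} C.~Chekuri and J.~Chuzhoy. Degree-3 treewidth sparsifiers. In \emph{Proc. SODA}, 2015. arXiv:1410.1016.

\bibitem{GM} M.~Grohe and D.~Marx. On tree width, bramble size, and expansion. \emph{J. Combin. Theory Ser. B}, 99(1):218--228, 2009.

\bibitem{HKPS} M.~Hatzel, P.~Komosa, M.~Pilipczuk, and M.~Sorge. Constant congestion brambles. arXiv:2008.02133.

\bibitem{KKPW} E.~J. Kim, S.~Kratsch, M.~Pilipczuk, and M.~Wahlstr\"om. Flow-augmentation II: undirected graphs. \emph{ACM Trans. Algorithms}, 2024.

\bibitem{KL} T.~Korhonen and D.~Lokshtanov. An improved parameterized algorithm for treewidth. In \emph{Proc. STOC}, 2023.

\bibitem{KOY} K.~Kozawa, Y.~Otachi, and K.~Yamazaki. Lower bounds for treewidth of product graphs. \emph{Discrete Appl. Math.}, 162:251--258, 2014.

\bibitem{Lag} J.~Lagergren. Upper bounds on the size of obstructions and intertwines. \emph{J. Combin. Theory Ser. B}, 73(1):7--40, 1998.

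\bibitem{LPTZ} E.~Lardas, E.~Protopapas, D.~M. Thilikos, and D.~Zoros. On strict brambles. arXiv:2201.05783, 2022.

\bibitem{MOR} D.~Marx, B.~O'Sullivan, and I.~Razgon. Finding small separators in linear time via treewidth reduction. \emph{ACM Trans. Algorithms}, 9(4), 2013.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph Minors. XX. Wagner's conjecture. \emph{J. Combin. Theory Ser. B}, 92(2):325--357, 2004.

\bibitem{ST} P.~D. Seymour and R.~Thomas. Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B}, 58(1):22--33, 1993.

\end{thebibliography}
\end{document}
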